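\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in, centering]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The helical maximal function]{An elementary proof of the $L^p$ bounds for the helical maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that the helical maximal operator is bounded on $L^p(\R^n)$ whenever $p>n\ge2$. This contains the theorem of Oh--Woo \cite{OW}, who reached some $p<2n-4$ in dimensions $n\ge5$, and recovers the sharp theorem of Gan--Oh--Shin \cite{GOS}. The argument rests on Plancherel's theorem and Newton's identities. It assumes no decoupling, wave envelope, local smoothing or multilinear restriction theorem.
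\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, and let $\gamma:(-1,1)\to\R^n$ be a smooth curve whose derivatives $\gamma'(s),\dots,\gamma^{(n)}(s)$ are linearly independent at every $s$. Given $\psi\in C_c^\infty((-1,1))$, consider the averages and the helical maximal function
\begin{equation}
 A_tf(x)=\int f\big(x-t\gamma(s)\big)\psi(s)\,ds,
 \qquad
 \mathscr Mf(x)=\sup_{t>0}|A_tf(x)|.
\end{equation}
The purpose of this paper is to prove the following theorem by elementary means.

\begin{theorem}\label{thm:main}
If $n\ge2$ and $p>n$, then
\begin{equation}
 \|\mathscr Mf\|_{L^p(\R^n)}\le C\|f\|_{L^p(\R^n)}
\end{equation}
with $C$ independent of $f$. In particular, for $n\ge5$ the estimate holds for all $p>2n-4-\epsilon_0$, where $\epsilon_0=n-4$.
\end{theorem}

The range $p>n$ is the best possible; see \cite{KLO23}. The case $n=2$ is Bourgain's theorem \cite{Bou}. For $n=3$, Pramanik--Seeger \cite{PS} treated large $p$, and the full range is due to Ko--Lee--Oh \cite{KLO22} and Beltran--Guo--Hickman--Seeger \cite{BGHS25}. For $n\ge4$, local smoothing estimates gave $p>2n-2$ in the work of Ko--Lee--Oh \cite{KLO23}, and then $p>2n-4$ in the work of Gan--Maldague--Oh \cite{GMO}. An example of Beltran--Hickman \cite{BH} shows that local smoothing alone gives no more.

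Oh--Woo \cite{OW} crossed this threshold by a small $\epsilon_0>0$ for $n\ge5$. They combined the plank decomposition and the $\ell^{p/2}$ estimates of \cite{GMO} with a multilinear restriction theorem and a broad-narrow analysis. Gan--Oh--Shin \cite{GOS} then proved Theorem~\ref{thm:main}. Their proof uses the same input from \cite{GMO}, a refined decoupling inequality derived from the Bourgain--Demeter--Guth theorem \cite{BDG}, and a weighted Kakeya-type estimate obtained by the high-low method. Thus only the proof given here is new. It uses none of these results, and quotes only textbook facts such as the Hardy--Littlewood maximal theorem and Marcinkiewicz interpolation.
\medskip

After an affine change of the parameter $s$, we may assume that $\gamma$ is smooth and nondegenerate near $[0,1]$ and that $\supp\psi\subset(0,1)$. We also normalize $|\psi|\le1$. As usual, it is enough to obtain decay at a single frequency.

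\begin{theorem}\label{thm:local}
For each $n<p<\infty$ there is $c>0$ such that
\begin{equation}
 \Big\|\sup_{1\le t\le2}|A_tf|\Big\|_{L^p(\R^n)}\lesssim_p R^{-c}\|f\|_{L^p(\R^n)}
\end{equation}
whenever $R\ge2$ is dyadic and $\supp\widehat f\subset\{R/2\le|\xi|\le2R\}$.
\end{theorem}

We deduce this from a weighted inequality for thickened averages. Fix a function $\rho$ on $\R$ with
\begin{equation}
 \rho(y)\sim(1+|y|)^{-2},\qquad \int\rho=1,\qquad \supp\widehat\rho\subset[-1,1].
\end{equation}
For example, convolve the Poisson kernel with a nonnegative Schwartz function that has the last two properties. Put $\rho_\mu(y)=\mu\rho(\mu y)$ and $\rho_{\vec\mu}=(\rho_{\mu_1},\dots,\rho_{\mu_n})$. For a tuple $\bk=(k_1,\dots,k_n)$ of integrable functions on $\R$, let
\begin{equation}
 S_s^{\bk}f(x,t)=\int_{\R^n}f\Big(x-t\gamma(s)-\sum_{j=1}^ny_j\gamma^{(j)}(s)\Big)\prod_{j=1}^nk_j(y_j)\,dy.
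\end{equation}
With $a$ standing for either $\psi$ or the constant $1$, define
\begin{equation}
 A_a^{\bk}f=\int_0^1S_s^{\bk}f\;a(s)\,ds,
 \qquad
 V_{\vec\mu}f=\int_0^1S_s^{\rho_{\vec\mu}}|f|\,ds.
\end{equation}
So $V_{\vec\mu}f$ averages $|f|$ over a $\mu_1^{-1}\times\dots\times\mu_n^{-1}$ plank that slides along the curve. It is positive everywhere unless $f=0$ almost everywhere.

\begin{definition}\label{def:adapted}
Let $\D=\{1,2,4,\dots\}$. For $\vec\lambda\in\D^n$, write $\lambda_*=\max_j\lambda_j$. We say that $\bk$ is adapted to $\vec\lambda$ if, for each $j$, we have $|k_j|\le\rho_{\lambda_j}$ and
\begin{equation}\label{eq:adapted}
 \supp\widehat{k_j}\subset
 \begin{cases}
 \{\lambda_j/2\le|r|\le2\lambda_j\}&\text{if }\lambda_j>1,\\
 [-2,2]&\text{if }\lambda_j=1.
 \end{cases}
\end{equation}
\end{definition}

\begin{theorem}\label{thm:weighted}
Let $\bk$ be adapted to $\vec\lambda\in\D^n$, and let $f\in L^2(\R^n)$ be nonzero with $|f|\le1$. Let $\sigma\in\{0,1\}$ and $m=n-1+\sigma$. Then, for every $\varepsilon>0$,
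\begin{equation}\label{eq:weighted}
 \int_{\R^n}\sup_{1\le t\le2}\frac{|A_a^{\bk}f(x,t)|^{2m}}{V_{\vec\lambda}f(x,t)^{m-1}}\,dx
 \lesssim_\varepsilon
 \lambda_*^{\varepsilon}\Big(\frac{\lambda_1}{\lambda_*}\Big)^{\sigma/n}\|f\|_2^2.
\end{equation}
\end{theorem}

The denominator is the key point. When $\sigma=0$, it lowers the homogeneity of the integrand from $2n-2$ to the critical exponent $n$. It is also a sum of logarithmically many averages of the same kind as the numerator, so it can be absorbed after H\"older's inequality. No separate Kakeya estimate is needed. The case $\sigma=1$ serves only to produce some decay at $p=2n$.

Several ideas in the proof come from earlier work. The orthogonality in Lemma~\ref{lem:orth} is classical for $m=2$ \cite{Fef}, and versions for general $m$ are in \cite{GGPRY,Hug}. Approximating a cone by a cylinder at each step of an iteration is the method of Pramanik--Seeger \cite{PS}. Sorting frequencies by the order of degeneracy of the phase follows \cite{BGHS21,KLO23,GGW,GMO}. Lemma~\ref{lem:weighted} can be viewed as one step of the refined decoupling argument of Guth--Iosevich--Ou--Wang \cite{GIOW}, with a weight in place of the multiplicity of wave packets. See \cite{CLPY} for a different weighted formulation, and \cite{Loss} for orthogonality against reciprocal weights. Finally, \cite{GOS} already uses refined decoupling to pass from positive sums to oscillatory sums in this problem, within an induction on the exponent.

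\subsection{Structure of the paper}
Section~\ref{sec:global} recalls the passage from Theorem~\ref{thm:local} to Theorem~\ref{thm:main}. Section~\ref{sec:reduction} contains the absorption argument and derives Theorem~\ref{thm:local} from Theorem~\ref{thm:weighted}. Section~\ref{sec:prelim} proves a weighted orthogonality inequality for a fixed number of functions. Section~\ref{sec:proof} iterates it to obtain Theorem~\ref{thm:weighted}.

\subsection{Notation}
Constants implied by $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $n$, $\gamma$ and $\psi$, and on any parameters shown as subscripts. We use $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. Points of $\R^{n+1}$ are written $z=(x,t)$, with dual variable $\zeta=(\xi,\tau)$. For a function $H$ of $(x,t)$, put $H^*(x)=\sup_{1\le t\le2}|H(x,t)|$.

Let $\Gamma(s)=(\gamma(s),1)$. The vectors $\Gamma(s),\Gamma'(s),\dots,\Gamma^{(n)}(s)$ form a basis of $\R^{n+1}$, uniformly for $s\in[0,1]$.

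Fix an even function $\varphi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. For $R>0$, let $P_R$ be the operator on $\R^n$ with multiplier $\varphi(|\xi|/R)-\varphi(2|\xi|/R)$.

\section{Theorem~\ref{thm:local} implies Theorem~\ref{thm:main}}\label{sec:global}

This step is standard. It suffices to consider $p<\infty$ and Schwartz functions $f$. For $j\in\mathbb Z$, write
\[
 f=f_j+\sum_{R\in\D,\,R\ge2}P_{2^{-j}R}f,\qquad \widehat{f_j}(\xi)=\varphi(2^j|\xi|)\widehat f(\xi).
\]
When $2^j\le t\le2^{j+1}$, the kernel of $f\mapsto A_tf_j$ is $O(2^{-jn}(1+2^{-j}|x|)^{-n-1})$. Hence $|A_tf_j|$ is controlled by the Hardy--Littlewood maximal function $\mathscr M_{\rm HL}f$, and
\[
 \mathscr Mf\lesssim\mathscr M_{\rm HL}f+\sum_{R\in\D,\,R\ge2}\Big(\sum_{j\in\mathbb Z}\sup_{2^j\le t\le2^{j+1}}|A_tP_{2^{-j}R}f|^p\Big)^{1/p}.
\]
By Theorem~\ref{thm:local} and scaling, the term indexed by $R$ has $L^p$ norm
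\[
 \lesssim_p R^{-c}\Big(\sum_j\|P_{2^{-j}R}f\|_p^p\Big)^{1/p}\lesssim R^{-c}\|f\|_p.
\]
The last inequality is clear for $p=2$ and $p=\infty$, and follows in between by interpolation. Summing in $R$ gives Theorem~\ref{thm:main}.

\section{Reduction to Theorem~\ref{thm:weighted}}\label{sec:reduction}

\subsection{Properties of the thickened averages}
Since $\rho$ is comparable to the Poisson kernel,
\begin{equation}\label{eq:rho}
 \rho_\mu(y+y')\lesssim(1+\mu|y'|)^2\rho_\mu(y),
 \qquad
 \rho_\mu*\rho_\nu\lesssim\rho_\nu\quad(0<\nu\le\mu).
\end{equation}
The function $v=S_s^{\rho_{\vec\mu}}|f|$ is constant in the direction $\Gamma(s)$. So the first bound in \eqref{eq:rho} gives, for all $\vec\mu\in(0,\infty)^n$,
\begin{equation}\label{eq:slow}
 v\Big(z+\sum_{j=0}^ny_j\Gamma^{(j)}(s)\Big)\lesssim v(z)\prod_{j=1}^n(1+\mu_j|y_j|)^2.
\end{equation}
Expanding $(0,t'-t)$ in the basis $(\Gamma^{(j)}(s))_j$ and integrating in $s$, we obtain
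\begin{equation}\label{eq:slow-t}
 V_{\vec\lambda}f(x,t')\lesssim(1+\lambda_*|t-t'|)^{2n}\,V_{\vec\lambda}f(x,t).
\end{equation}
For fixed $s$ and $t$, the operator $f\mapsto S_s^{\bk}f(\cdot,t)$ has Fourier multiplier
\begin{equation}\label{eq:multiplier}
 e^{-it\xi\cdot\gamma(s)}\prod_{j=1}^n\widehat{k_j}\big(\xi\cdot\gamma^{(j)}(s)\big).
\end{equation}

Define functions $\beta_\nu$ on $\R$, for $\nu\in\D$, by $\widehat{\beta_1}=\varphi$ and $\widehat{\beta_\nu}(r)=\varphi(r/\nu)-\varphi(2r/\nu)$ if $\nu>1$. Then
\[
 |\beta_\nu|\lesssim\rho_\nu,\qquad \sum_{\nu\le\mu}\widehat{\beta_\nu}(r)=\varphi(r/\mu)\quad(\mu\in\D).
\]
Up to a constant factor, the tuple $\beta_{\vec\lambda}=(\beta_{\lambda_1},\dots,\beta_{\lambda_n})$ is adapted to $\vec\lambda$.

\subsection{Absorbing the weight}
For the rest of this section we assume Theorem~\ref{thm:weighted}.

\begin{proposition}\label{prop:critical}
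Let $\bk$, $\vec\lambda$ and $f$ be as in Theorem~\ref{thm:weighted}. Then, for every $\varepsilon>0$,
\begin{equation}
 \|(A_a^{\bk}f)^*\|_n^n\lesssim_\varepsilon\lambda_*^\varepsilon\|f\|_2^2.
\end{equation}
\end{proposition}

\begin{proof}
Fix $f$ and $\Lambda\in\D$, and let
\[
 B=\max\big\{\|(V_{\vec\mu}f)^*\|_n:\ \vec\mu\in\D^n,\ \mu_*\le\Lambda\big\}.
\]
By \eqref{eq:slow-t} and Minkowski's inequality, $0<B\lesssim\Lambda^{2n}\|f\|_n<\infty$.

Let $\bk$ be adapted to any $\vec\lambda$ with $\lambda_*\le\Lambda$. Put $F=A_a^{\bk}f$ and $V=V_{\vec\lambda}f$, and write
\[
 |F|^n=\Big(\frac{|F|^{2n-2}}{V^{n-2}}\Big)^{\frac n{2n-2}}\,(V^n)^{\frac{n-2}{2n-2}}.
\]
The two outer exponents add up to $1$. H\"older's inequality and Theorem~\ref{thm:weighted} with $\sigma=0$ therefore give
\begin{equation}\label{eq:absorb}
 \|(A_a^{\bk}f)^*\|_n^{2n-2}\lesssim_\varepsilon\Lambda^\varepsilon\|f\|_2^2\,B^{n-2}.
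\end{equation}
The same bound holds for $|f|$, which has the same $B$.

For $\mu\in\D$, the Fourier support of $\rho$ gives $\rho_\mu=\sum_{\nu\le\mu}\rho_\mu*\beta_\nu$. Moreover, $|\rho_\mu*\beta_\nu|\lesssim\rho_\nu$ by \eqref{eq:rho}. Hence, if $\mu_*\le\Lambda$, then $V_{\vec\mu}f$ is a sum of at most $(1+\log_2\Lambda)^n$ terms $CA_1^{\bk}|f|$, to each of which \eqref{eq:absorb} applies. It follows that
\[
 B^{2n-2}\lesssim_\varepsilon\Lambda^{2\varepsilon}\|f\|_2^2\,B^{n-2},
 \qquad\text{that is,}\qquad
 B^n\lesssim_\varepsilon\Lambda^{2\varepsilon}\|f\|_2^2.
\]
Insert this in \eqref{eq:absorb} and take $\Lambda=\lambda_*$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local} assuming Theorem~\ref{thm:weighted}}
Let $P=P_{R/2}+P_R+P_{2R}$, so that $Pf=f$ for the functions in Theorem~\ref{thm:local}. Let $E\subset\R^n$ have finite measure, and put $g=P\mathbf 1_E$ and $G(x,t)=A_tg(x)$. Then $\|g\|_\infty\lesssim1$ and $\|g\|_2^2\lesssim|E|$. By \eqref{eq:multiplier},
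\begin{equation}\label{eq:decomp}
 G=\sum_{\vec\lambda\in\D^n}A_\psi^{\beta_{\vec\lambda}}g.
\end{equation}
Since $\max_j|\xi\cdot\gamma^{(j)}(s)|\sim|\xi|$, only the $O((\log R)^n)$ terms with $\lambda_*\sim R$ can be nonzero. Proposition~\ref{prop:critical} yields
\begin{equation}\label{eq:Ln}
 \|G^*\|_n^n\lesssim_\varepsilon R^\varepsilon|E|.
\end{equation}

Next we show that
\begin{equation}\label{eq:L2n}
 \|G^*\|_{2n}^{2n}\lesssim_\varepsilon R^{\varepsilon-\frac1{5n}}|E|.
\end{equation}
Choose $R_1\in\D$ with $R_1\sim R^{4/5}$. The terms of \eqref{eq:decomp} with $\lambda_1\le R_1$ obey this bound by Theorem~\ref{thm:weighted} with $\sigma=1$, because $V_{\vec\lambda}g\lesssim1$. Let $H$ be the sum of the other terms. Then $H(\cdot,t)$ is obtained from $g$ by the multiplier
\[
 \mathfrak m_t(\xi)=\int e^{-it\xi\cdot\gamma(s)}\Big(1-\varphi\big(\xi\cdot\gamma'(s)/R_1\big)\Big)\psi(s)\,ds.
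\]
We have $|\xi\cdot\gamma'(s)|\ge R_1$ on the support of the integrand. For $|\xi|\sim R$ and $1\le t\le2$, one integration by parts gives $|\mathfrak m_t(\xi)|\lesssim RR_1^{-2}$ and $|\partial_t\mathfrak m_t(\xi)|\lesssim R^2R_1^{-2}$. By the fundamental theorem of calculus and Plancherel's theorem,
\[
 \|H^*\|_2^2\le\int_1^2\!\!\int_{\R^n}\big(|H|^2+2|H||\partial_tH|\big)\,dx\,dt\lesssim R^3R_1^{-4}|E|\sim R^{-1/5}|E|.
\]
As $\|H\|_\infty\lesssim(\log R)^n$, this proves \eqref{eq:L2n}.

For a measurable function $t:\R^n\to[1,2]$, consider the linear operator $Uf(x)=A_{t(x)}Pf(x)$. We use the Marcinkiewicz theorem in its restricted form \cite[Theorem~1.4.19]{Gra}. It says that bounds $\|U\mathbf 1_E\|_q\le M_q|E|^{1/q}$ for $q=n$ and $q=2n$ imply
\[
 \|U\|_{L^p\to L^p}\lesssim_p M_n^{1-\theta}M_{2n}^{\theta},\qquad \frac1p=\frac{1-\theta}n+\frac\theta{2n},\quad 0<\theta<1.
\]
By \eqref{eq:Ln} and \eqref{eq:L2n} with $\varepsilon$ small, this norm is $O_p(R^{-c})$ for some $c=c(p,n)>0$, uniformly in the function $t$. This proves Theorem~\ref{thm:local} for $n<p<2n$. Interpolation with $\|U\|_{L^\infty\to L^\infty}\lesssim1$ covers the larger exponents. \qed

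\section{Preliminaries for the proof of Theorem~\ref{thm:weighted}}\label{sec:prelim}

Let $K\ge2$ and $1\le m\le n$ be integers. From now on, implicit constants are independent of $K$ unless $K$ appears as a subscript. For $1\le\alpha\le K$ and $r>0$, let
\begin{equation}
 \Theta_\alpha(r)=\bigcup_{u\in[\frac{\alpha-1}K,\frac\alpha K]}\big\{\omega\in\R^{n+1}:\ |\omega_j-u^j|\le r\ \text{ for }1\le j\le m\big\}.
\end{equation}
We will be free to take $r$ as small as we like in terms of $K$, so a compactness argument suffices to separate sums of these sets.

\subsection{Orthogonality}

\begin{lemma}\label{lem:orth}
There is $\kappa_0=\kappa_0(K,n)\in(0,1/K)$ with the following property. If $G_1,\dots,G_K\in L^2(\R^{n+1})$ and each $\widehat{G_\alpha}$ has compact support in $\Theta_\alpha(2\kappa_0)$, then
\begin{equation}
 \Big\|\sum_\alpha G_\alpha\Big\|_{2m}^{2m}\le3^mm!\,\Big(\sum_\alpha\|G_\alpha\|_{2m}^2\Big)^m.
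\end{equation}
\end{lemma}

\begin{proof}
By Newton's identities, the power sums $u_1^j+\dots+u_m^j$, $1\le j\le m$, determine the polynomial $\prod_q(X-u_q)$. They therefore define a continuous injection on the compact set $\{0\le u_1\le\dots\le u_m\le1\}$, and its inverse is uniformly continuous. Choose $\kappa_0$ so that, for each $m\le n$, two points of this set whose power sums differ by at most $4m\kappa_0$ differ by less than $1/K$ in every coordinate.

Expand $(\sum_\alpha G_\alpha)^m$ into the products $G_{\alpha_1}\cdots G_{\alpha_m}$. Such a product has Fourier support in
\[
 \Theta_{\alpha_1}(2\kappa_0)+\dots+\Theta_{\alpha_m}(2\kappa_0).
\]
If the sets belonging to $(\alpha_q)$ and $(\alpha_q')$ meet, then $|\alpha_q-\alpha_q'|\le1$ for all $q$ once both tuples are put in increasing order. So no point lies in more than $3^mm!$ of these sets. By Plancherel's theorem,
\[
 \Big\|\sum_\alpha G_\alpha\Big\|_{2m}^{2m}\le3^mm!\sum_{\alpha_1,\dots,\alpha_m}\|G_{\alpha_1}\cdots G_{\alpha_m}\|_2^2,
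\]
and H\"older's inequality finishes the proof.
\end{proof}

\subsection{Inserting weights}

\begin{lemma}\label{lem:weighted}
Let $G_1,\dots,G_K\in L^2(\R^{n+1})$, where each $\widehat{G_\alpha}$ has compact support in $\Theta_\alpha(\kappa_0)$. Let $w_1,\dots,w_K$ be positive measurable functions with
\begin{equation}\label{eq:w}
 w_\alpha(z+z')\le C_0(1+\kappa_0|z'|)^{2n}w_\alpha(z)\qquad(z,z'\in\R^{n+1}).
\end{equation}
Then
\begin{equation}
 \int\frac{|\sum_\alpha G_\alpha|^{2m}}{(\sum_\alpha w_\alpha)^{m-1}}\lesssim_{C_0}\sum_\alpha\int\frac{|G_\alpha|^{2m}}{w_\alpha^{m-1}}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a nonzero Schwartz function $\eta$ on $\R^{n+1}$ with Fourier support in the unit ball, and put
\[
 \eta_y(z)=\kappa_0^{(n+1)/(2m)}\eta(\kappa_0(z-y)).
\]
If $w$ satisfies \eqref{eq:w}, then both $w(y)/w(z)$ and its reciprocal are at most $C_0(1+\kappa_0|z-y|)^{2n}$. Hence $\int|\eta_y(z)|^{2m}w(y)^{1-m}\,dy\sim_{C_0}w(z)^{1-m}$, and for every $G$,
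\begin{equation}\label{eq:localize}
 \int\frac{|G|^{2m}}{w^{m-1}}\sim_{C_0}\int\frac{\|\eta_yG\|_{2m}^{2m}}{w(y)^{m-1}}\,dy.
\end{equation}
This applies to each $w_\alpha$ and to their sum.

The function $\eta_yG_\alpha$ has Fourier support in $\Theta_\alpha(2\kappa_0)$. By Lemma~\ref{lem:orth} and H\"older's inequality in $\alpha$,
\[
 \Big\|\eta_y\sum_\alpha G_\alpha\Big\|_{2m}^{2m}
 \lesssim\Big(\sum_\alpha\|\eta_yG_\alpha\|_{2m}^2\Big)^m
 \le\Big(\sum_\alpha w_\alpha(y)\Big)^{m-1}\sum_\alpha\frac{\|\eta_yG_\alpha\|_{2m}^{2m}}{w_\alpha(y)^{m-1}}.
\]
Divide by $(\sum_\alpha w_\alpha(y))^{m-1}$, integrate in $y$, and use \eqref{eq:localize} on both sides.
\end{proof}

\section{Proof of Theorem~\ref{thm:weighted}}\label{sec:proof}

We repeatedly divide $[0,1]$ into $K$ equal parts, and apply Lemma~\ref{lem:weighted} at all but $O_K(1)$ of the steps. The integer $K$ will be chosen at the end in terms of $\varepsilon$. Put $\kappa=c_0\kappa_0$, where $c_0\in(0,1)$ depends only on $\gamma$ and is fixed in Lemma~\ref{lem:rescale}.

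\subsection{Setup}
Use a smooth partition of unity to split each $\widehat{k_j}$ into $O(1/\kappa)$ pieces supported in intervals of length $\kappa\lambda_j$. The inverse Fourier transform of each piece is bounded by $C\rho_{\lambda_j}*\rho_{\kappa\lambda_j}\lesssim\rho_{\kappa\lambda_j}$. At the cost of a factor $O_K(1)$, it therefore suffices to prove \eqref{eq:weighted} for nonzero kernels that satisfy \eqref{eq:adapted} and
\begin{equation}\label{eq:fine}
 |k_j|\le\rho_{\kappa\lambda_j},\qquad \operatorname{diam}(\supp\widehat{k_j})\le\kappa\lambda_j.
\end{equation}

For $s\in[0,1]$ and closed intervals $I\subset[0,1]$, define
\[
 F_s(x,t)=\rho(t)a(s)S_s^{\bk}f(x,t),\qquad v_s=S_s^{\rho_{\kappa\vec\lambda}}|f|,\qquad
 F_I=\frac1{|I|}\int_IF_s\,ds,\qquad v_I=\frac1{|I|}\int_Iv_s\,ds.
\]
Since $\rho\le\frac1{2\pi}\|\widehat\rho\|_1\le1$ and $|f|\le1$, we have $|F_I|\le v_I\le1$. Consequently
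\begin{equation}\label{eq:monotone}
 \mathcal E_q(I):=\int_{\R^{n+1}}\frac{|F_I|^{2q}}{v_I^{q-1}}\quad\text{is nonincreasing in }q.
\end{equation}

By \eqref{eq:multiplier},
\[
 \widehat{F_s}(\zeta)=a(s)\widehat f(\xi)\,\widehat\rho\big(\zeta\cdot\Gamma(s)\big)\prod_{j=1}^n\widehat{k_j}\big(\zeta\cdot\Gamma^{(j)}(s)\big),
\]
which is supported in
\[
 \Pi_s=\big\{\zeta:\ |\zeta\cdot\Gamma(s)|\le1,\ \ \zeta\cdot\Gamma^{(j)}(s)\in\supp\widehat{k_j}\ \text{ for }1\le j\le n\big\}.
\]
So $\widehat{F_I}$ is supported in the compact set $\bigcup_{s\in I}\Pi_s$. Let $\Omega_I$ be the projection of this set to the $\xi$ variables. By the Cauchy--Schwarz inequality and Plancherel's theorem,
\begin{equation}\label{eq:L2}
 \mathcal E_1(I)\le\frac1{|I|}\int_I\|F_s\|_2^2\,ds\lesssim\int_{\Omega_I}|\widehat f|^2.
\end{equation}

The function $F=F_{[0,1]}=\rho(t)A_a^{\bk}f$ has Fourier support in $\{|\tau|\lesssim\lambda_*\}$. It is therefore reproduced by convolution in $t$ with a Schwartz function at scale $\lambda_*^{-1}$, and H\"older's inequality gives
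\[
 |F(x,t)|^{2m}\lesssim\lambda_*\int_\R|F(x,t')|^{2m}(1+\lambda_*|t-t'|)^{-2n^2}\,dt'.
\]
We also have $\rho\sim1$ on $[1,2]$ and $v_{[0,1]}\sim_KV_{\vec\lambda}f$. Together with \eqref{eq:slow-t}, these facts bound the left side of \eqref{eq:weighted} by $O_K(\lambda_*\mathcal E_m([0,1]))$. It remains to show, for a suitable $K=K(\varepsilon)$, that
\begin{equation}\label{eq:goal}
 \mathcal E_m([0,1])\lesssim_K\lambda_*^{-1+\varepsilon}(\lambda_1/\lambda_*)^{\sigma/n}\|f\|_2^2.
\end{equation}

\subsection{The dominant derivative at each scale}
Put $\lambda_0=1$. For integers $\ell\ge0$, let
\[
 h_\ell=\max_{0\le j\le n}\lambda_jK^{-j\ell},
\]
and let $L_\ell$ be the least $j$ at which the maximum is attained. Then $h_0=\lambda_*$ and $n\ge L_0\ge L_1\ge\cdots$. Let $N$ be the first index with $L_N=0$, and let $N'\le N$ be the first index with $L_{N'}\le1$. We have
\begin{equation}\label{eq:count}
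 N\le1+\log_K\lambda_*,\qquad
 \prod_{\ell<N}K^{-L_\ell}\le\lambda_*^{-1},\qquad
 K^{-N'}\le(\lambda_1/\lambda_*)^{1/n}.
\end{equation}
The first bound holds because $L_\ell=0$ once $K^\ell\ge\lambda_*$. The second follows from $K^{-L_\ell}\le h_{\ell+1}/h_\ell$ and $h_N=1$. The third follows from $\lambda_*K^{-nN'}\le h_{N'}\le\lambda_1$.

Call an index $\ell<N$ \emph{regular} if
\begin{equation}\label{eq:regular}
 K^{-\ell}\le\kappa\qquad\text{and}\qquad\lambda_jK^{-j\ell}\le\kappa h_\ell\quad\text{for all }j\in\{0,\dots,n\}\setminus\{L_\ell\}.
\end{equation}
If $\ell$ is not regular, then the interval $(\kappa,1]$ contains either $K^{-\ell}$ or one of the ratios $(\lambda_j/\lambda_{j'})K^{(j'-j)\ell}$ with $j\ne j'$. Each of these is a geometric progression in $\ell$, and has at most $1+\log_K(1/\kappa)$ terms in that interval. Hence only $O_K(1)$ indices fail to be regular.

\subsection{Rescaling}
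At a regular index, a linear change of variables produces the situation of Lemma~\ref{lem:weighted}.

\begin{lemma}\label{lem:rescale}
Let $\ell<N$ be regular, and put $\delta=K^{-\ell}$ and $L=L_\ell$. For each interval $[s_0,s_0+\delta]\subset[0,1]$ there is an invertible linear map $T$ of $\R^{n+1}$ such that the following hold for all $s=s_0+\delta u$ with $0\le u\le1$.
\begin{enumerate}
\item If $\zeta\in\Pi_s$, then $|(T^\top\zeta)_j-u^j|\le\kappa_0$ for $1\le j\le L$.
\item $v_s(z+Tz')\lesssim(1+\kappa_0|z'|)^{2n}v_s(z)$ for all $z,z'\in\R^{n+1}$.
\item If $L\ge2$, then $(T^\top\zeta)_1$ depends only on $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $L\ge1$, we have $\lambda_L\delta^L>1$, and so $\lambda_L>1$. Pick $b\in\supp\widehat{k_L}$. Then $|b|\delta^L\sim h_\ell$ by \eqref{eq:adapted}. Define
\[
 X_q(s)=\frac{\delta^q\,\Gamma^{(q)}(s)}{b\,\delta^L}\qquad(0\le q\le n).
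\]
By \eqref{eq:fine} and \eqref{eq:regular}, every $\zeta\in\Pi_s$ satisfies
\begin{equation}\label{eq:pairing}
 \zeta\cdot X_L(s)=1+O(\kappa),\qquad \zeta\cdot X_q(s)=O(\kappa)\quad(q\ne L).
\end{equation}
Expand $\delta^r\Gamma^{(r)}(s_0)$ by Taylor's formula about $s$, up to the term containing $\Gamma^{(n)}(s)$. The remainder is $O(\delta^{n+1})$, so its coordinates in the basis $(\delta^q\Gamma^{(q)}(s))_{q=0}^n$ are $O(\delta)$. As $\delta\le\kappa$, we get
\begin{equation}\label{eq:taylor}
 X_r(s_0)=\sum_{q=r}^n\frac{(-u)^{q-r}}{(q-r)!}X_q(s)+\sum_{q=0}^nO(\kappa)X_q(s)\qquad(0\le r\le n).
\end{equation}

For $1\le j\le L$, let the $j$th column of $T$ be $(-1)^jj!\,X_{L-j}(s_0)$. Let the remaining columns be $X_L(s_0),\dots,X_n(s_0)$. By \eqref{eq:pairing} and \eqref{eq:taylor},
\[
 (T^\top\zeta)_j=(-1)^jj!\;\zeta\cdot X_{L-j}(s_0)=u^j+O(\kappa)\qquad(\zeta\in\Pi_s,\ 1\le j\le L).
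\]
This gives (1) if $c_0$ is small enough. By \eqref{eq:taylor} again, $Tz'=\sum_qy_q\Gamma^{(q)}(s)$ with
\[
 |y_q|\lesssim|z'|\delta^q/h_\ell\le|z'|/\lambda_q.
\]
So (2) follows from \eqref{eq:slow} with $\vec\mu=\kappa\vec\lambda$. Finally, the last coordinate of $\Gamma^{(L-1)}$ vanishes when $L\ge2$, which gives (3).
\end{proof}

\subsection{The iteration}
For $0\le\ell\le N$, put
\[
 m_\ell=\max\{1,\,L_\ell-1+\sigma\}.
\]
Then $m\ge m_0\ge\dots\ge m_N=1$, and $m_\ell\le L_\ell$ for $\ell<N$. Let $D_\ell$ be the least constant such that
\[
 \mathcal E_{m_\ell}(I)\le D_\ell\int_{\Omega_I}|\widehat f|^2
\]
for all closed intervals $I\subset[0,1]$ of length $K^{-\ell}$. By \eqref{eq:L2}, $D_N\lesssim1$. We claim that, for $\ell<N$,
\begin{equation}\label{eq:step}
 D_\ell\le C_\ell D_{\ell+1}\cdot
 \begin{cases}
 K^{-L_\ell-\sigma}&\text{if }L_\ell\ge2,\\
 K^{-1}&\text{if }L_\ell=1.
 \end{cases}
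\end{equation}
Here $C_\ell$ is a constant $C\ge1$ independent of $K$ if $\ell$ is regular, and $C_\ell=K^{2n+2}$ otherwise.

To prove the claim, let $|I|=K^{-\ell}$, and divide $I$ into consecutive intervals $I_1,\dots,I_K$ of equal length. Then
\[
 F_I=K^{-1}\sum_\alpha F_{I_\alpha},\qquad v_I=K^{-1}\sum_\alpha v_{I_\alpha}.
\]
Since $m_\ell\ge m_{\ell+1}$, \eqref{eq:monotone} gives
\begin{equation}\label{eq:children}
 \sum_\alpha\mathcal E_{m_\ell}(I_\alpha)\le D_{\ell+1}\int_{\Omega_I}|\widehat f|^2\sum_\alpha\mathbf 1_{\Omega_{I_\alpha}}.
\end{equation}

Suppose that $\ell$ is regular. By parts (1) and (2) of Lemma~\ref{lem:rescale}, we may apply Lemma~\ref{lem:weighted} with the exponent $m_\ell\le L_\ell$ to $G_\alpha=F_{I_\alpha}\circ T$ and $w_\alpha=v_{I_\alpha}\circ T$. The Jacobian of $T$ appears on both sides, and we obtain
\[
 \mathcal E_{m_\ell}(I)=K^{-m_\ell-1}\int\frac{|\sum_\alpha F_{I_\alpha}|^{2m_\ell}}{(\sum_\alpha v_{I_\alpha})^{m_\ell-1}}\lesssim K^{-m_\ell-1}\sum_\alpha\mathcal E_{m_\ell}(I_\alpha).
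\]
If $L_\ell=1$, then $m_\ell+1=2$, and we use $\sum_\alpha\mathbf 1_{\Omega_{I_\alpha}}\le K$ in \eqref{eq:children}. If $L_\ell\ge2$, then $m_\ell+1=L_\ell+\sigma$. In this case, by parts (1) and (3) of Lemma~\ref{lem:rescale}, a single linear function of $\xi$ maps each $\Omega_{I_\alpha}$ into the $\kappa_0$-neighborhood of $[\frac{\alpha-1}K,\frac\alpha K]$. As $\kappa_0<1/K$, it follows that $\sum_\alpha\mathbf 1_{\Omega_{I_\alpha}}\le3$. Both cases give \eqref{eq:step}.

If $\ell$ is not regular, we use only $|F_I|\le\max_\alpha|F_{I_\alpha}|$ and $v_I\ge K^{-1}\max_\alpha v_{I_\alpha}$. They imply $\mathcal E_{m_\ell}(I)\le K^n\sum_\alpha\mathcal E_{m_\ell}(I_\alpha)$. Then $D_\ell\le K^{n+1}D_{\ell+1}$ by \eqref{eq:children}, and \eqref{eq:step} follows because $L_\ell+\sigma\le n+1$.

Now multiply the inequalities \eqref{eq:step} for $0\le\ell<N$. Exactly $N'$ of the indices have $L_\ell\ge2$, and only $O_K(1)$ are not regular. By \eqref{eq:count},
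\[
 D_0\lesssim_KC^N\,K^{-\sigma N'}\prod_{\ell<N}K^{-L_\ell}\lesssim\lambda_*^{-1+\log_KC}\,(\lambda_1/\lambda_*)^{\sigma/n}.
\]
Choose $K$ so large that $\log_KC\le\varepsilon$. Since $\mathcal E_m([0,1])\le\mathcal E_{m_0}([0,1])\lesssim D_0\|f\|_2^2$, this proves \eqref{eq:goal}, and with it Theorem~\ref{thm:weighted}. \qed

\end{document}
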